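\documentclass[twoside, 11pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[dvipsnames]{xcolor}
\usepackage[colorlinks]{hyperref}
\usepackage{geometry}

\definecolor{bordeau}{rgb}{0.5,0,0}
\definecolor{BleuMinuit}{RGB}{0,51,102}
\hypersetup{citecolor=BleuMinuit, linkcolor=bordeau, urlcolor=BleuMinuit}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{\sc Remark}
\newtheorem{assumption}{\sc Assumptions}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Fb}{\overline{\mathbb{F}}_p}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Lift}{\mathfrak{L}}
\newcommand{\End}{\mathrm{End}}
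\newcommand{\id}{\mathrm{id}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Ver}{\mathrm{Ver}}
\newcommand{\et}{\textnormal{\'et}}

\title{Formality of smooth proper varieties with torsion coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an integral form of the theorem of Deligne, Griffiths, Morgan and Sullivan. For every smooth and proper complex variety, there is an integer $N$ such that its cochain algebra is gauge $n$-formal over any ring in which $N\cdot(n+1)!$ is invertible. Thus, for almost all primes $p$, the operations $m_3,\dots,m_p$ of its minimal model modulo $p$ can all be removed. The bound is optimal, and it fails for some rationally formal finite complexes. The proof turns the action of tame inertia into derivations of the minimal model, and averages these derivations over the Galois group to show that the truncated Kaledin class vanishes.
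\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{\textcolor{bordeau}{Introduction}}

Let $X$ be a smooth and proper complex variety. By the theorem of Deligne, Griffiths, Morgan and Sullivan \cite{DGMS75}, its rational cochain algebra is \emph{formal}. One way to express this is to transfer the product of cochains to an $A_\infty$-algebra structure
\[ \left(H^*(X;\Q),\ m_2,\ m_3,\ m_4,\ \dots\right) \]
on the cohomology. The theorem says that an $\infty$-isotopy removes all the operations except the cup product $m_2$. The transfer also makes sense over a commutative ring $R$, provided that the cohomology is free. Following \cite{Emp24}, the algebra $C^*(X;R)$ is called \emph{gauge $n$-formal} if an $\infty$-isotopy removes $m_3,\dots,m_{n+2}$. This article determines which primes need to be inverted for this to be possible. \bigskip

\paragraph{\bf Torsion coefficients}
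Some primes depending on $X$ have to be inverted: Ekedahl \cite{Eke86} found smooth projective varieties with non-zero triple Massey products modulo $p$. If $H^1(X;\Q)=0$, only finitely many operations can be non-zero, and clearing denominators shows that $X$ is formal modulo almost every prime. Otherwise there are infinitely many operations, and each one may bring new denominators. This does happen. P\'al and Quick \cite{PQ26} recently proved that, for every prime $p$, a curve of genus at least two is gauge $(2p-3)$-formal but not gauge $(2p-2)$-formal over $\F_p$. The rational theorem only provides, for each $n$, a finite set of bad primes. It says nothing about the following question.

\begin{center}
\emph{Up to which order is a smooth and proper variety formal modulo a large prime $p$?}
\end{center}

\medskip

\paragraph{\bf Frobenius weights}
The known approach goes back to \cite{Sul77}: an automorphism of the cochains forces formality as long as its eigenvalues satisfy no resonance. Cirici and Horel \cite{CH22} and Drummond-Cole and Horel \cite{DCH21} applied this modulo $p$ to varieties on whose cohomology a Frobenius element acts by powers of a single integer, such as complements of arrangements. In the best case, they reach gauge $(p-2)$-formality. Emprin \cite[Section~4.4]{Emp24} extended the criterion to arbitrary automorphisms and recovered the rational formality of all smooth and proper varieties. Modulo $p$, however, Weil numbers of different weights can be congruent. For a general variety and a fixed Frobenius element, their size excludes resonances only up to an order proportional to $\log p$. We show that the bound $p-2$ nevertheless holds for every smooth and proper variety. \bigskip

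\noindent\textbf{Theorem \ref{main}.} \textit{Let $X$ be a smooth and proper complex variety. There exists an integer $N\geqslant 1$ with the following property. For every $n\geqslant 1$ and every commutative ring $R$ in which $N\cdot (n+1)!$ is a unit, the algebra $C^*(X;R)$ is gauge $n$-formal. In particular, it is gauge $(p-2)$-formal over $\Z_{(p)}$ and over $\F_p$ for all but finitely many primes $p$.} \bigskip

\noindent For almost all $p$, it follows that no Massey product of length at most $p$ is essential modulo $p$, and that the cup product determines the group algebra $\F_p[\pi_1(X)]$ modulo the $(p+1)^{\text{st}}$ power of its augmentation ideal, see Corollary \ref{consequences}. The factor $(n+1)!$ cannot be replaced by $n!$. \bigskip

\noindent\textbf{Theorem \ref{threefold}.} \textit{There exists a smooth projective threefold $X$ such that, for every prime $p$, the algebra $C^*(X;\F_p)$ is not gauge $(p-1)$-formal.} \bigskip

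\noindent Theorem \ref{main} is not a consequence of rational formality. It is an additional restriction on the homotopy types of smooth and proper varieties. \bigskip

\noindent\textbf{Theorem \ref{complex}.} \textit{There exists a finite CW complex $Y$ which is formal over $\Q$ and such that $C^*(Y;\F_p)$ is not gauge $\frac{p+1}{2}$-formal for any prime $p\geqslant 5$ with $p\equiv\pm3 \pmod 8$.} \bigskip

\paragraph{\bf Derivations in place of automorphisms}
The truncated Kaledin class of \cite{Kal07,Emp24} vanishes exactly when the Euler operator, which multiplies $H^k$ by $k$, lifts to a derivation of the truncated minimal model. This point of view also appears in \cite{AS16} and \cite{Emp26}. Its advantage here is that derivations can be added. We may therefore lift many operators separately, none of which has to be free of resonances.

We define $X$ over a number field and use the places above $p$ itself. At such a place, the weights of tame inertia are small compared with $p$. They grade the minimal model up to order about $p$, and so they give a derivation, analogous to the operator of Sen \cite{Sen73}. We then show that a linear combination of Galois conjugates of these derivations agrees with the Euler operator up to a nilpotent term. This is a substitute, modulo $p$, for the fact that the degree of a class is the sum of its two Hodge indices. It proves gauge $(p-2-2\dim X)$-formality. The last few orders are handled by a Galois element acting as a homothety.

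The arithmetic tools are classical. Lemma \ref{determinant} is the determinant argument of Faltings \cite[\S5]{Fal83}, applied to all cohomology groups. Proposition \ref{homothety} is in the line of results of Bogomolov \cite{Bog80}, Serre and Wintenberger \cite{Win02} on homotheties, and of Hui \cite{Hui15} on Galois images modulo $p$. We give a direct proof of the form that we need. Homotheties were used by Litt \cite{Lit18} to control denominators in completed group algebras. Our method does not apply to non-algebraic compact K\"ahler manifolds, and we do not know whether Theorem \ref{main} holds for them. \bigskip

\paragraph{\bf Outline of the paper}
Section \ref{section1} gives formality criteria in terms of derivations and automorphisms of a minimal model. Section \ref{section2} studies the Galois action on cohomology modulo a large prime. The two are combined in Section \ref{section3} to prove Theorem \ref{main}. Section \ref{section4} contains the two examples. \bigskip

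\noindent\textbf{Notations and conventions.}
\begin{itemize}
\item[$\centerdot$] Gradings are cohomological, and cochains are regarded as dg associative algebras.
\item[$\centerdot$] Varieties are geometrically connected. The cochains of a complex variety are the singular cochains of its space of complex points.
\item[$\centerdot$] The absolute Galois group of a field $K$ is denoted by $G_K$, and $\chi : G_\Q\to\F_p^\times$ is the cyclotomic character. Frobenius elements are geometric.
\end{itemize}

\section{\textcolor{bordeau}{Formality criteria in terms of derivations}}\label{section1}

This section is purely algebraic. We fix a commutative ring $R$, a graded $R$-module $H$ which is free of finite rank, and an $A_\infty$-algebra structure $m=(m_2,m_3,\dots)$ on $H$ with zero differential.

\subsection{Gauge $n$-formality}
The structure $m$ amounts to a codifferential $b$ on the tensor coalgebra $B=\bigoplus_{i\geqslant1}(sH)^{\otimes i}$. We say that a multilinear map $H^{\otimes i}\to H$ has \emph{order $j$} if it has degree $-j$. Thus $m_{j+2}$ has order $j$. A coalgebra endomorphism or a coderivation $D$ of degree zero is given by components $D_j:H^{\otimes (j+1)}\to H$ of order $j\geqslant 0$. We call $D_0$ its \emph{linear part}. An \emph{$\infty$-isotopy} is a coalgebra automorphism $F$ with $F_0=\id$. It transforms $b$ into $FbF^{-1}$.

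A dg algebra whose cohomology $H$ is free of finite rank has a \emph{minimal model} $(H,m)$, which is unique up to $\infty$-isotopy \cite{Kad80}. An automorphism of the dg algebra in the homotopy category gives an automorphism of $(B,b)$, whose linear part is the induced map on cohomology.

\begin{definition}
The structure $m$ is \emph{gauge $n$-formal} if it is $\infty$-isotopic to a structure $m'$ with $m'_3=\dots=m'_{n+2}=0$. A dg algebra is gauge $n$-formal if its minimal model is.
\end{definition}

\noindent Let $B_n\subset B$ be the subcoalgebra of words of length at most $n+2$, and let $B_\infty=B$. Every $\infty$-isotopy of $B_n$ extends to $B$.

\begin{definition}
An \emph{$n$-derivation}, resp.\ an \emph{$n$-automorphism}, of $m$ is a coderivation, resp.\ a coalgebra automorphism, of $B_n$ which has degree zero and commutes with $b$. We denote by
\[\Lift_n\subset\End(H)\]
the set of linear parts of $n$-derivations. The \emph{Euler operator} $E\in \End(H)$ is the multiplication by $k$ on $H^k$.
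\end{definition}

\noindent The set $\Lift_n$ is an $R$-submodule. It is stable under conjugation by the linear parts of $n$-automorphisms, and it does not change when $m$ is replaced by an $\infty$-isotopic structure.

\subsection{Lifting the Euler operator}
The next lemma is the usual Poincar\'e--Dulac argument. For automorphisms, it is the criterion of \cite[Section~4.4]{Emp24}.

\begin{lemma}\label{resonance}
Let $1\leqslant n\leqslant\infty$. Suppose that $m$ has an $n$-derivation $D$, resp.\ an $n$-automorphism $D$, such that $\ad(D_0)$, resp.\ $\Ad(D_0)-\id$, is invertible on the multilinear maps of order $j$, for all $1\leqslant j\leqslant n$. Then $m$ is gauge $n$-formal. If $n=\infty$, it is formal.
\end{lemma}

\begin{proof}
Suppose that $D_1=\dots=D_{j-1}=0$ for some $j\leqslant n$. Let $F$ be the $\infty$-isotopy with a single higher component $\phi$, of order $j$. Conjugation by $F$ does not change the components of $D$ of order less than $j$. It adds to $D_j$ the term $-\ad(D_0)\phi$, resp.\ $-\big((\Ad(D_0)-\id)\phi\big)\circ D_0^{\otimes(j+1)}$. We can thus choose $\phi$ so that the new component $D_j$ vanishes. By induction, we may assume that $D_1=\dots=D_n=0$. For $n=\infty$, the infinite composite of these $\infty$-isotopies converges, since their orders increase.

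The component $D_{n+1}$ does not contribute to the commutator with $b$ on $B_n$, because $m_1=0$. Hence $\ad(D_0)$, resp.\ $\Ad(D_0)-\id$, kills $m_{j+2}$ for $j\leqslant n$. These operations are therefore zero.
\end{proof}

\begin{proposition}\label{euler}
Let $n\geqslant1$ be such that $n!$ is a unit in $R$.
\begin{enumerate}
\item The structure $m$ is gauge $n$-formal if and only if $E\in\Lift_n$.
\item If $R$ is local and $\Lift_n$ contains an operator $D_0$ such that $D_0-E$ is nilpotent modulo the maximal ideal, then $m$ is gauge $n$-formal.
\item Suppose that, for each maximal ideal $\mathfrak p\subset R$, the structure $m$ becomes gauge $n$-formal over some faithfully flat $R_{\mathfrak p}$-algebra. Then $m$ is gauge $n$-formal.
\end{enumerate}
\end{proposition}

\begin{proof}
The operator $\ad(E)$ is the multiplication by $-j$ on maps of order $j$. If $m_3=\dots=m_{n+2}=0$, then $E$ is itself an $n$-derivation. The converse follows from Lemma \ref{resonance}. This proves Point (1). In Point (2), the operator $\ad(D_0)+j$ is nilpotent modulo the maximal ideal on maps of order $j$ and of any given arity, so Lemma \ref{resonance} applies again.

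Finally, the condition $E\in\Lift_n$ says that the equation
\begin{equation}\label{kaledin}
[b,\,E+D_1+\dots+D_n]=0 \quad\text{on } B_n
\end{equation}
has a solution. This is a finite system of inhomogeneous linear equations over $R$ in the coefficients of $D_1,\dots,D_n$. Solvability of such a system can be checked locally and after a faithfully flat extension. This gives Point (3).
\end{proof}

\begin{remark}
The components of $[b,E]$ are the maps $j\,m_{j+2}$, which form the Kaledin cocycle. Equation (\ref{kaledin}) says that the $n^{\text{th}}$-truncated Kaledin class is zero. Points (1) and (3) are thus reformulations of the obstruction theory and of the descent theorem of \cite[Sections~2.4 and~4.1]{Emp24}.
\end{remark}

\subsection{Automorphisms of finite order}

\begin{lemma}\label{finite}
Let $R=\Z_p$, let $n$ be finite and let $g$ be an $n$-automorphism of $m$. There exist a structure $m'$ which is $\infty$-isotopic to $m$ and a linear automorphism $u$ of $H$ such that
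\begin{itemize}
\item[$\centerdot$] $u$ has finite order prime to $p$ and commutes with $m'_2,\dots,m'_{n+2}$;
\item[$\centerdot$] the reduction of $u$ modulo $p$ is the semisimple part of the reduction of $g_0$.
\end{itemize}
\end{lemma}

\begin{proof}
The $n$-automorphisms form a closed subgroup of $\mathrm{GL}(B_n)$, and the latter has an open pro-$p$ subgroup. The closure of the group generated by $g$ is thus the product of a pro-$p$ group and of a finite cyclic group of order prime to $p$. Let $\gamma$ be the component of $g$ in the second factor, let $M$ be its order and set $u=\gamma_0$. The reduction of $u$ is the prime-to-$p$ part of the reduction of $g_0$, that is, its semisimple part.

Let $\pi:B_n\to sH$ be the projection. The map $\phi=\frac1M\sum_{i=0}^{M-1}u^{-i}\pi\gamma^i$ is the identity on $sH$ and satisfies $\phi\gamma=u\phi$. The $\infty$-isotopy $F$ with $\pi F=\phi$ therefore conjugates $\gamma$ into the strict automorphism defined by $u$. We take for $m'$ the structure $FbF^{-1}$.
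\end{proof}

\section{\textcolor{bordeau}{The Galois action modulo large primes}}\label{section2}

We now construct the operators to which Section \ref{section1} will be applied. Section \ref{2.2} computes the determinants of the irreducible factors of the cohomology. This is used in Section \ref{2.3} to recover the Euler operator from inertia, and in Section \ref{2.4} to produce homotheties.

\subsection{The arithmetic setting}\label{2.1}
We need the following two results on linear groups.

\begin{theorem}[{\cite[Theorem~1]{Ser94}}]\label{serre}
Let $U$ and $U'$ be semisimple representations of a group over a field of characteristic $p$. If $\dim U+\dim U'<p+2$, then $U\otimes U'$ is semisimple.
\end{theorem}

\begin{theorem}[{\cite[Theorem~0.2]{LP11}}]\label{larsenpink}
For every $h$, there is a constant $J(h)$ with the following property. Every finite subgroup $\Gamma$ of $\mathrm{GL}_h$ over a field of characteristic $p>0$ has normal subgroups $\Gamma_3\subset\Gamma_2\subset\Gamma_1$ such that $[\Gamma:\Gamma_1]\leqslant J(h)$, the group $\Gamma_1/\Gamma_2$ is a product of finite simple groups of Lie type in characteristic $p$, the group $\Gamma_2/\Gamma_3$ is abelian of order prime to $p$, and $\Gamma_3$ is a $p$-group.
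\end{theorem}

\begin{assumption}\label{assumptions}
Let $X$ be a smooth and proper variety of dimension $d$ over a number field $K\subset\mathbb C$. We assume that, for every finite place $v$ of $K$ and every prime $p$ with $v\nmid p$, the inertia group $I_v$ acts unipotently on $H^*_\et(X_{\overline K},\Q_p)$.
\end{assumption}

\noindent This assumption always holds after a finite extension of $K$, see \cite[Proposition~6.3.2]{Ber97}. We fix the following data, which do not depend on $p$:
\begin{itemize}
\item[$\centerdot$] the sum $h$ of the Betti numbers of $X$, an integer $J\geqslant J(h)$, and $f=(hJ[K:\Q])!$;
\item[$\centerdot$] a prime $\ell$ which is unramified in $K$ and above which $X$ has good reduction.
\end{itemize}
We say that $p$ is \emph{large} if it exceeds a bound depending only on $X$, $K$ and these data. In particular, a large prime $p$ is unramified in $K$, the variety $X$ has good reduction above $p$, and its cohomology has no $p$-torsion. We set
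\[V^k=H^k_\et(X_{\overline K},\F_p)\otimes\Fb\ ,\qquad V=\bigoplus_kV^k\ .\]
The inertia groups at the finite places not dividing $p$ act unipotently on $V$.

Let $w$ be a place above $p$ of a number field. We denote by $f_w$ its residual degree, and by $\theta_w:I_w\to\F_{p^f}^\times\subset\Fb^\times$ a fundamental character of level $f$, see \cite[\S1.7]{Ser72}. It is surjective.

\begin{theorem}[{\cite{FL82,FM87}, see also \cite{Car08}}]\label{tame}
Let $p$ be large and let $v\mid p$ be a place of $K$. Every Jordan--H\"older factor of $V^k$ as a representation of $I_v$ is a character
\[\theta_v^{-(a_0+a_1p+\dots+a_{f-1}p^{f-1})}\ ,\qquad 0\leqslant a_i\leqslant k\ .\]
\end{theorem}

\noindent These characters have level at most $h$, so they can indeed be written in level $f$. We call the integers $a_i$ the \emph{digits} of the character. They are well defined thanks to the following observation.
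\begin{equation}\label{digits}
\text{If } |c_i|\leqslant p-2 \text{ for all } i \text{ and } \sum_{i<f}c_ip^i\equiv0 \pmod{p^f-1}\ , \text{ then all the } c_i \text{ vanish.}
\end{equation}
Indeed, the sum has absolute value less than $p^f-1$, so it is zero. Successive reductions modulo $p$ then give $c_0=0$, $c_1=0$, and so on.

\subsection{Determinants}\label{2.2}
Let $p$ be large. Let $L/K$ be an extension of degree at most $J$ which is unramified at the finite places not dividing $p$. Let $U$ be a Jordan--H\"older factor of $V^k$ as a representation of $G_L$, and let $r$ be its dimension.

If $w$ is a place of $L$ above a place $v\mid p$ of $K$, with ramification index $e\leqslant J$, then $\theta_v$ restricts to $\theta_w^e$ for compatible choices. Theorem \ref{tame} thus gives
\[\det U|_{I_w}=\theta_w^{-\sum_{i<f}A_{w,i}\,p^i}\ ,\qquad 0\leqslant A_{w,i}\leqslant 2dhJ\ ,\]
where $A_{w,i}$ is $e$ times the sum of the $i^{\text{th}}$ digits of the $r$ characters occurring in $U$. The character $\det U|_{I_w}$ extends to the decomposition group, so it is equal to its $p^{f_w}$-th power. Since $f_w$ divides $f$, it follows from (\ref{digits}) that $A_{w,i}$ depends only on $i$ modulo $f_w$. We set
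\[t(U)=\sum_{w\mid p}\ \sum_{i<f_w}A_{w,i}\ .\]
Let $\Ver:G_\Q^{\mathrm{ab}}\to G_L^{\mathrm{ab}}$ be the transfer.

\begin{lemma}\label{determinant}
For $p$ large, and for all $L$ and $U$ as above, we have
\[(\det U)\circ\Ver=\chi^{-t(U)}\qquad\text{and}\qquad t(U)=\tfrac12\,k\,r\,[L:\Q]\ .\]
\end{lemma}

\begin{proof}
Set $\psi=\det U$ and $t=t(U)$. Under class field theory, the transfer corresponds to the inclusion of the id\`eles of $\Q$ into those of $L$. We normalize the reciprocity maps so that $\chi$ corresponds on $\Z_p^\times$ to the reduction modulo $p$. A fundamental character of level $f_w$ then corresponds to the reduction of the units of $L_w$ modulo $w$. Hence the component of $\psi$ at $w$ sends $x\in\Z_p^\times$ to $x^{-\sum_{i<f_w}A_{w,i}}$ modulo $p$. Moreover, $\psi$ is unramified at the finite places not dividing $p$. The character $(\psi\circ\Ver)\chi^t$ of $G_\Q$ is therefore unramified at every prime, so it is trivial.

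We evaluate this identity at a Frobenius element at $\ell$, which is unramified in $L$. This gives
\[\prod_{w\mid\ell}\psi(\mathrm{Frob}_w)=\ell^{\,t}\quad\text{in }\Fb\ .\]
By \cite[Corollaire~3.3.9]{Del80}, the characteristic polynomial on $H^k_\et(X_{\overline K},\Q_p)$ of a Frobenius element at a place $v\mid\ell$ of $K$ has integer coefficients and does not depend on $p$. Its complex roots have absolute value $\ell^{kf_v/2}$. The left-hand side above is thus the reduction of an algebraic integer $\beta$, a product of powers of such roots, of absolute value $\ell^{kr[L:\Q]/2}$.

Both $\beta$ and $t$ belong to finite sets which do not depend on $p$, $L$ or $U$. So $\beta-\ell^t$ belongs to a fixed finite set of algebraic integers, and it is divisible by a prime above $p$. For $p$ large, it is zero. The formula for $t$ follows by comparing absolute values.
\end{proof}

\subsection{Inertia operators}\label{2.3}
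For each place $v\mid p$ of $K$, we choose $\tau_v\in I_v$ such that $\zeta_v=\theta_v(\tau_v)$ generates $\F_{p^f}^\times$.

\begin{definition}\label{inertia}
The \emph{inertia operator} $\Theta_v\in\End(V)$ is the multiplication by
\[f_v\cdot(a_0+\dots+a_{f-1})\]
on the generalized eigenspace of $\tau_v$ for the eigenvalue $\zeta_v^{-\sum a_ip^i}$, where $0\leqslant a_i\leqslant 2d$.
\end{definition}

\begin{proposition}\label{average}
For $p$ large, the $\Fb$-linear span of the $G_K$-conjugates of the operators $\Theta_v$ contains an operator $D_0$ such that $D_0-E$ is nilpotent.
\end{proposition}

\begin{proof}
Choose a Jordan--H\"older filtration of each $G_K$-module $V^k$. Let $U_1,\dots,U_s$ be all the factors, and let $k_j$ be the degree of $U_j$. Each $\Theta_v$ is a polynomial in $\tau_v$. Hence $\Theta=\sum_{v\mid p}\Theta_v$ preserves the filtrations, and so do its conjugates. The span of these conjugates thus maps $G_K$-equivariantly to
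\[W=\End(U_1)\oplus\dots\oplus\End(U_s)\ .\]
Let $W'$ be its image. By the periodicity of the digits and by Lemma \ref{determinant} for $L=K$, we have
\[\mathrm{tr}(\Theta\mid U_j)=f\cdot t(U_j)=c\,k_j\dim U_j\ ,\qquad\text{where } c=\tfrac12f\,[K:\Q]\ .\]
For $p$ large, the constant $c$ and the dimensions of the $U_j$ are invertible modulo $p$, and $W$ is semisimple by Theorem \ref{serre}. The equivariant projection of $W$ onto its invariants therefore preserves the submodule $W'$. By Schur's lemma, this projection sends an endomorphism of $U_j$ to its trace divided by $\dim U_j$. It thus sends the image of $\Theta$ to the family of scalars $(ck_j)_j$.

Dividing by $c$, we obtain an operator $D_0$ in the span which acts by $k_j$ on each $U_j$. Then $D_0-E$ preserves the filtrations and vanishes on their factors, so it is nilpotent.
\end{proof}

\subsection{Homotheties}\label{2.4}

\begin{proposition}\label{homothety}
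For $p$ large, there exist $\gamma\in G_K$ and an element $\beta\in\F_p^\times$ of order greater than $2d$ such that, for all $k$, the only eigenvalue of $\gamma$ on $V^k$ is $\beta^k$.
\end{proposition}

\begin{proof}
Let $\Gamma$ be the image of $G_K$ in the linear group of the semisimplification of $V$. We apply Theorem \ref{larsenpink} to it. A normal $p$-subgroup acts trivially on a semisimple representation, so $\Gamma_3=1$ and $\Gamma_2$ is abelian. The group $\Gamma_1/\Gamma_2$ permutes the eigenspaces of $\Gamma_2$, and there are at most $h$ of them. This group is generated by its elements of order $p>h$, so it fixes every eigenspace. It follows that $\Gamma_2$ acts by scalars on each irreducible factor $U$ for $\Gamma_1$. Moreover $\Gamma_1=[\Gamma_1,\Gamma_1]\,\Gamma_2$, since $\Gamma_1/\Gamma_2$ is perfect.

Let $L/K$ be the extension corresponding to $\Gamma_1$. It has degree at most $J<p$. The inertia groups at the finite places not dividing $p$ map to $p$-subgroups of $\Gamma$, which lie in $\Gamma_1$. Hence Lemma \ref{determinant} applies to $L$. Let $\alpha$ be a generator of $\F_p^\times$ and choose $\delta\in G_\Q$ with $\chi(\delta)=\alpha^{-1}$. Lift $\Ver(\delta)$ to $G_L$, and write its image in $\Gamma_1$ as the product of an element of $[\Gamma_1,\Gamma_1]$ and of an element $z\in\Gamma_2$. If $U$ has degree $k$ and dimension $r$, then $z$ acts on $U$ by a scalar $z_U$ which satisfies
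\[z_U^{\,r}=\alpha^{kr[L:\Q]/2}\ .\]
Since $r$ divides $h!$, the element $z^{2\cdot h!}$ acts on $U$ by $\beta^k$, where $\beta=\alpha^{h![L:\Q]}$. The order of $\beta$ is at least $(p-1)/(h!\,J\,[K:\Q])$, which exceeds $2d$ for $p$ large. We take for $\gamma$ any preimage of $z^{2\cdot h!}$.
\end{proof}

\section{\textcolor{bordeau}{Formality of smooth and proper varieties}}\label{section3}

We first treat one large prime at a time, and then assemble the results.

\subsection{Formality at a large prime}
We work under Assumptions \ref{assumptions}, with $p$ large. Let $(H,m)$ be the minimal model of $C^*(X;\Z_p)$. By Artin's comparison theorem, this dg algebra is quasi-isomorphic to the algebra of \'etale cochains of $X_{\overline K}$ with coefficients in $\Z_p$, on which $G_K$ acts, see \cite[Section~3]{CH22} and \cite[Section~4.4]{Emp24}. Consequently,
\begin{equation}\label{lift}
\text{every } \gamma\in G_K \text{ acts on } H \text{ as the linear part of an automorphism of } (B,b)\ .
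\end{equation}
Let $S$ be the ring of Witt vectors of $\Fb$. It is faithfully flat over $\Z_p$, and the reduction of $H\otimes S$ modulo $p$ is $V$.

\begin{proposition}\label{almost}
The structure $m$ is gauge $n_0$-formal for $n_0=p-2-2d$.
\end{proposition}

\begin{proof}
Let $\Lift$ be the module $\Lift_{n_0}$ of the structure $m\otimes S$. We first show that each inertia operator $\Theta_v$ lies in the reduction of $\Lift$ modulo $p$.

We apply Lemma \ref{finite} to a lift of $\tau_v$ given by (\ref{lift}), and obtain a structure $m'$ and an automorphism $u$. Over $S$, the operator $u$ is diagonalizable, and its eigenvalues are the Teichm\"uller lifts of those of $\tau_v$ on $V$. By Theorem \ref{tame}, we get a decomposition
\[H^k\otimes S=\bigoplus_{a\in\{0,\dots,k\}^f}H^k_a\ ,\]
where $u$ acts on $H^k_a$ by the lift of $\zeta_v^{-\sum a_ip^i}$. Let $0\leqslant j\leqslant n_0$, and consider a non-zero component
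\[H^{k_1}_{a^1}\otimes\dots\otimes H^{k_{j+2}}_{a^{j+2}}\longrightarrow H^k_a\]
of $m'_{j+2}$. We have $k_1+\dots+k_{j+2}=k+j$ and $k\leqslant2d$. The integers $c_i=a^1_i+\dots+a_i^{j+2}-a_i$ therefore satisfy
\[-2d\leqslant c_i\leqslant j+2d\leqslant p-2\ .\]
Since $m'_{j+2}$ commutes with $u$, the sum $\sum c_ip^i$ is divisible by $p^f-1$. By (\ref{digits}), all the $c_i$ vanish. In other words, the operations $m'_2,\dots,m'_{n_0+2}$ are homogeneous for the grading by $a\in\Z^f$. The operator which multiplies $H^k_a$ by $f_v\sum_ia_i$ is thus an $n_0$-derivation of $m'\otimes S$. It lies in $\Lift$, and it reduces to $\Theta_v$.

By (\ref{lift}), the module $\Lift$ is stable under conjugation by $G_K$. Proposition \ref{average} now provides $D_0\in\Lift$ such that $D_0-E$ is nilpotent modulo $p$. We conclude by Points (2) and (3) of Proposition \ref{euler}.
\end{proof}

\begin{proposition}\label{local}
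The structure $m$ is gauge $(p-2)$-formal.
\end{proposition}

\begin{proof}
Let $\gamma$ and $\beta$ be as in Proposition \ref{homothety}, and let $e>2d$ be the order of $\beta$. We apply Lemma \ref{finite} to a lift of $\gamma$, with $n=p-2$. The resulting automorphism $u$ acts on $H^k$ by the Teichm\"uller lift of $\beta^k$. After an $\infty$-isotopy, we may therefore assume that
\[m_{j+2}=0\qquad\text{whenever } j\leqslant p-2 \text{ and } e\nmid j\ .\]
By Propositions \ref{almost} and \ref{euler}, there is an $n_0$-derivation $D=E+D_1+\dots+D_{n_0}$. Let $D'$ be the coderivation of $B_{p-2}$ obtained by keeping only the components $D_j$ with $e\mid j$.

All the components of $[b,D']$ on $B_{p-2}$ have order divisible by $e$. Those of order at most $n_0$ agree with the corresponding components of $[b,D]$, so they vanish. Since $e$ divides $p-1$, any multiple of $e$ not exceeding $p-2$ is at most $p-1-e\leqslant n_0$. Hence $[b,D']=0$ on $B_{p-2}$. This shows that $E\in\Lift_{p-2}$, and Proposition \ref{euler} applies.
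\end{proof}

\subsection{The integral formality theorem}

\begin{theorem}\label{main}
Let $X$ be a smooth and proper complex variety. There exists an integer $N\geqslant 1$ with the following property. For every $n\geqslant 1$ and every commutative ring $R$ in which $N\cdot (n+1)!$ is a unit, the algebra $C^*(X;R)$ is gauge $n$-formal. In particular, it is gauge $(p-2)$-formal over $\Z_{(p)}$ and over $\F_p$ for all but finitely many primes $p$.
\end{theorem}

\begin{proof}
The variety $X$ is a complex fiber of a smooth and proper family over a smooth connected $\overline\Q$-variety. By Ehresmann's theorem, it is diffeomorphic to the fiber over a $\overline\Q$-point. We may thus suppose that Assumptions \ref{assumptions} hold.

Let $N$ be the product of the finitely many primes which are not large, and let $R_n=\Z[1/(N(n+1)!)]$. The cohomology of $X$ over $R_n$ is free, and its minimal model is compatible with extension of scalars. A prime $p$ which is not a unit in $R_n$ is large and satisfies $n\leqslant p-2$. By Proposition \ref{local}, the minimal model becomes gauge $n$-formal over $\Z_p$, which is faithfully flat over $\Z_{(p)}$. By Point (3) of Proposition \ref{euler}, it is gauge $n$-formal over $R_n$. The same then holds over every $R_n$-algebra.
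\end{proof}

\begin{corollary}\label{consequences}
Let $X$ be a smooth and proper complex variety. The following assertions hold for all but finitely many primes $p$.
\begin{enumerate}
\item Let $3\leqslant r\leqslant p$, and let $x_1,\dots,x_r\in H^*(X;\F_p)$ be homogeneous classes with $x_ix_{i+1}=0$ for all $i$. The Massey product $\langle x_1,\dots,x_r\rangle$ is defined and contains zero.
\item Let $I$ be the augmentation ideal of $\F_p[\pi_1(X)]$. Let $Q$ be the quotient of the tensor algebra on $H_1(X;\F_p)$ by the ideal generated by the image of the dual of the cup product $H_2\to H_1\otimes H_1$. There is an isomorphism of algebras
\[\F_p[\pi_1(X)]/I^{p+1}\cong Q/Q_{>p}\ .\]
\end{enumerate}
\end{corollary}

\begin{proof}
Choose a minimal model with $m_3=\dots=m_p=0$ and an $\infty$-quasi-isomorphism from it to the cochains. Denote by $F^{(i)}$ its component of arity $i$. Up to the usual signs, the cochains $F^{(j-i+1)}(x_i,\dots,x_j)$ form a defining system, whose associated cocycle is the coboundary of $F^{(r)}(x_1,\dots,x_r)$. This proves Point (1).

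By \cite{Sta75}, the algebra $\F_p[\pi_1(X)]/I^{p+1}$ is the degree zero homology of the cobar construction on chains, truncated at length $p$. This can be computed with the minimal model. It is then the tensor algebra on $H_1$, truncated in the same way, modulo the image of the dual of $m_2+\dots+m_p$. Point (2) follows; compare with \cite[Theorem~1.1]{PQ26}.
\end{proof}

\section{\textcolor{bordeau}{Optimality}}\label{section4}

This section shows that the bound in Theorem \ref{main} cannot be improved, and that it does not hold for all rationally formal spaces. In both cases, non-formality is detected by cohomology with local coefficients.

\subsection{Twisted cohomology}

\begin{lemma}\label{twist}
Let $Y$ be a connected finite CW complex such that $C^*(Y;\F_p)$ is gauge $(r-2)$-formal, and set $H=H^*(Y;\F_p)$. Let $\Lambda=\F_p\oplus\m$ be a finite dimensional associative algebra, where $\m$ is an ideal with $\m^r=0$. To every $a\in H^1\otimes\m$ with $a^2=0$, one can associate, naturally in $\Lambda$, a homomorphism
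\[\rho_a:\pi_1(Y)\to1+\m\ ,\qquad\rho_a\equiv1+a\pmod{\m^2}\ ,\]
with the following property. Let $M$ be the bimodule $\Lambda$ or its linear dual. Let $a$ and $a'$ be two such elements, and let $\gamma\in\pi_1(Y)$ act on $M$ by $\mu\mapsto\rho_a(\gamma)\,\mu\,\rho_{a'}(\gamma)^{-1}$. Then $C^*(Y;M)$ is quasi-isomorphic to
\[\big(H\otimes M,\ x\mapsto ax-(-1)^{|x|}xa'\big)\ .\]
If $\Lambda$ is commutative, the quasi-isomorphism is $\Lambda$-linear.
\end{lemma}

\begin{proof}
Let $C$ be the normalized cochain algebra of a reduced simplicial model of $Y$. Let $F$ be an $\infty$-quasi-isomorphism to $C$ from a minimal model with $m_3=\dots=m_r=0$. All the terms $m_i(a,\dots,a)$ vanish: for $i=2$ by assumption, for $3\leqslant i\leqslant r$ by the choice of the model, and for $i>r$ because $\m^r=0$. So $a$ is a Maurer--Cartan element, and so is its image $F_*(a)\in C^1\otimes\m$. The Maurer--Cartan equation for $F_*(a)$ says that $\rho_a=1+F_*(a)$ is a homomorphism.

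Twisting $F$ on the left by $a$ and on the right by $a'$ gives a chain map $H\otimes M\to C\otimes M$. Filtering $M$ by powers of $\m$ shows that it is a quasi-isomorphism. The target computes $C^*(Y;M)$. The differential of the source is a signed sum of terms $m_i(a,\dots,a,x,a',\dots,a')$. Those with $i>r$ contain at least $r$ factors from $\m$, so only the terms with $i=2$ remain.
\end{proof}

\subsection{A threefold which is not gauge $(p-1)$-formal}
Let $T$ be an elliptic curve and let $A=T\times T$. Let $T_1=T\times0$, let $T_2=0\times T$, and let $T_3$ be the diagonal. We choose three distinct points $z_1,z_2,z_3\in\mathbb P^1$.

\begin{theorem}\label{threefold}
Let $X$ be the blow-up of $A\times\mathbb P^1$ along the three disjoint curves $T_j\times\{z_j\}$. For every prime $p$, the algebra $C^*(X;\F_p)$ is not gauge $(p-1)$-formal.
\end{theorem}

\begin{proof}
We have $\pi_1(X)=\pi_1(A)=\Z^4$. Choose a basis $\gamma_1,\delta_1,\gamma_2,\delta_2$ such that $\pi_1(T_1)$, $\pi_1(T_2)$ and $\pi_1(T_3)$ have respective bases $(\gamma_1,\delta_1)$, $(\gamma_2,\delta_2)$ and $(\gamma_1+\gamma_2,\delta_1+\delta_2)$. For every local system $M$ on $A$, the blow-up formula gives
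\begin{equation}\label{blowup}
C^*(X;M)\simeq C^*(A;M)\oplus C^*(A;M)[-2]\oplus\bigoplus_{j=1}^3C^*(T_j;M)[-2]\ .
\end{equation}
The cohomology $H^*(X;\F_p)$ has the same decomposition as a module over $H^*(A;\F_p)$.

Suppose that $C^*(X;\F_p)$ is gauge $(p-1)$-formal. We apply Lemma \ref{twist} with $r=p+1$ to
\[M=\Lambda=\F_p[a_1,\dots,a_4,a'_1,\dots,a'_4]/(\text{terms of degree}>p)\ ,\]
where $a,a'\in H^1\otimes\m$ have coordinates $a_i$ and $a'_i$ in the dual basis. By naturality, there are truncated polynomials $P_\gamma$ in four variables such that $\rho_a(\gamma)=P_\gamma(a)$ and $\rho_{a'}(\gamma)=P_\gamma(a')$. They satisfy $P_{\gamma+\gamma'}=P_\gamma P_{\gamma'}$ and $P_\gamma(a)\equiv1+a(\gamma)$ modulo $\m^2$.

Each summand of (\ref{blowup}) is a Koszul complex on the elements $P_\gamma(a)/P_\gamma(a')-1$, where $\gamma$ runs over a basis of the relevant fundamental group. The complex of Lemma \ref{twist} is the analogous sum of Koszul complexes on the elements $a(\gamma)-a'(\gamma)$. These two complexes of finite free $\Lambda$-modules are quasi-isomorphic, and their differentials vanish modulo $\m$. They are therefore isomorphic. For the torus $A$, the two sequences differ by an invertible matrix, so the corresponding Koszul complexes are isomorphic as well.

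We compare the cokernels of the differentials from degree $3$ to degree $4$, and cancel the contributions of $A$ by the Krull--Schmidt theorem. This gives $\bigoplus_j\Lambda/I_j\cong\bigoplus_j\Lambda/I'_j$, where
\[I_j=\big(P_\gamma(a)-P_\gamma(a')\ ;\ \gamma\in\pi_1(T_j)\big)\quad\text{and}\quad I'_j=\big(a(\gamma)-a'(\gamma)\ ;\ \gamma\in\pi_1(T_j)\big)\ .\]
Cyclic modules over $\Lambda$ are indecomposable, so the two families of ideals agree up to a permutation. Looking at linear terms, we find that $I_j=I'_j$ for each $j$. In other words, for $\gamma\in\pi_1(T_j)$, the polynomial $P_\gamma(a)$ depends only on the restriction of $a$ to $\pi_1(T_j)$.

We now substitute $a=(x,0,y,0)$ in the identity $P_{\gamma_1+\gamma_2}=P_{\gamma_1}P_{\gamma_2}$. We obtain polynomials $Q_1,Q_2,Q_3$ in one variable, each equal to $1+x$ modulo $x^2$, such that
\[Q_3(x+y)=Q_1(x)Q_2(y)\quad\text{in }\F_p[x,y]/(x,y)^{p+1}\ .\]
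Setting $x=0$ or $y=0$ shows that they are all equal to a single polynomial $Q$. Then $Q(x)^p=Q(px)=1$ modulo $x^{p+1}$. On the other hand, $Q(x)^p=1+x^p$ modulo $x^{p+1}$. This is a contradiction.
\end{proof}

\subsection{A rationally formal complex with large denominators}
The idea of encoding an exponential recurrence in a finite complex comes from Anick \cite{Ani85}. Let $G$ be the product of the free group on $g,g'$ and of the free group on $h,h'$. Let
\[Y_0=\big((S^1\vee S^1)\times(S^1\vee S^1)\big)\vee S^2\vee S^2\ .\]
We have $\pi_1(Y_0)=G$, and $\pi_2(Y_0)$ is the free right $\Z[G]$-module on two classes $e_1,e_2$. Set $\xi=(g'-1)(h'-1)$. We define $Y$ by attaching five $3$-cells to $Y_0$ along
\begin{gather*}
\sigma_1=e_1(gh^{-2}-1)\ ,\qquad\sigma_2=e_2(gh^{-1}-1)\ ,\\
\sigma_3=(e_1-e_2)(g'-1)\ ,\qquad\sigma_4=(e_1+e_2)(h'-1)\ ,\qquad\sigma_5=e_1\,g\,\xi\ .
\end{gather*}
All the differentials of the cellular chain complex of $Y$ vanish.

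\begin{theorem}\label{complex}
The complex $Y$ is formal over $\Q$. For every prime $p\geqslant5$ with $p\equiv\pm3\pmod8$, the algebra $C^*(Y;\F_p)$ is not gauge $\frac{p+1}2$-formal.
\end{theorem}

\begin{proof}
Let us prove the first assertion. Using successively $\sigma_1$, $\sigma_3$, $\sigma_2$ and $\sigma_4$, we find that
\begin{equation}\label{doubling}
e_1\,g\,\xi\equiv e_1h^2\xi\equiv e_2h^2\xi\equiv e_2\,g^2\xi\equiv-e_1\,g^2\xi
\end{equation}
modulo the submodule generated by these four elements. Consider the self-map of $Y_0$ which squares $g,g',h,h'$ and has degree $4$ on both spheres. For $i\leqslant4$, it sends $\sigma_i$ to $4\sigma_i(\gamma_i+1)$, where $\gamma_i$ is $gh^{-2}$, $gh^{-1}$, $g'$ or $h'$ respectively. By (\ref{doubling}), it sends $\sigma_5$ to $-4\sigma_5(g'+1)(h'+1)$ modulo $\sigma_1,\dots,\sigma_4$. It therefore extends to a self-map of $Y$. The eigenvalues of this map on $H^k(Y;\Q)$ are all equal to $2^k$, except for one eigenvalue $-2^4$ on $H^3$.

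On multilinear maps of order $j\geqslant1$, the eigenvalues of the conjugation are then of the form $2^{-j}(-2)^{\varepsilon-i}$, with $\varepsilon\in\{0,1\}$ and $i\geqslant0$. Such a number has absolute value $1$ only when $j=\varepsilon=1$ and $i=0$, and it is then equal to $-1$. By Lemma \ref{resonance} with $n=\infty$, the complex $Y$ is formal over $\Q$.

Let us prove the second assertion. Set $n=(p-1)/2$ and $r=n+3$. We have $r\leqslant p$, and $2^n=-1$ in $\F_p$ because $2$ is not a square modulo $p$. Let
\[\Lambda=\big(\F_p\langle x,x'\rangle\otimes\F_p\langle y,y'\rangle\big)/(\text{terms of degree}\geqslant r)\ .\]
Any homomorphism $G\to\Lambda^\times$ which sends $g,g',h,h'$ to $1+x,1+x',1+y,1+y'$ modulo $\m^2$ induces an isomorphism $\F_p[G]/I^r\cong\Lambda$. Indeed, the induced map is surjective, and the two algebras have the same dimension by the Magnus expansion. Let $P$ be the right $\Lambda$-module with generators $e_1,e_2$ and relations
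\begin{equation}\label{linear}
e_1(x-2y)\ ,\qquad e_2(x-y)\ ,\qquad(e_1-e_2)x'\ ,\qquad(e_1+e_2)y'\ .
\end{equation}
These are the linear parts of $\sigma_1,\dots,\sigma_4$. The linear part of $\sigma_5$ is zero.

Suppose that $C^*(Y;\F_p)$ is gauge $(r-2)$-formal. We apply Lemma \ref{twist} to the tautological element $a$, to $a'=0$, and to the dual $M$ of $\Lambda$. The group $H^3(Y;M)$ is the cokernel of the map $M^2\to M^5$ given by the five attaching maps. The cup product $H^1\otimes H^2\to H^3$ is given by their linear parts, see e.g.\ \cite{PS10}. The lemma shows that the two resulting maps $M^2\to M^5$ have the same rank. Dually, we obtain
\begin{equation}\label{dimension}
\dim\big(\pi_2(Y)\otimes_{\Z[G]}\F_p[G]/I^r\big)=\dim P\ .
\end{equation}

We now compute the left-hand side in another way. Since $r\leqslant p$, we can identify $\F_p[G]/I^r$ with $\Lambda$ by sending $g,g',h,h'$ to the exponentials of $x,x',y,y'$. For $z\in\m$, the element $\exp(z)-1$ is the product of $z$ by a unit. Hence $\sigma_1,\dots,\sigma_4$ generate the same submodule as the relations (\ref{linear}). The left-hand side of (\ref{dimension}) is thus the dimension of $P/\sigma_5\Lambda$, where
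\[\sigma_5=e_1\exp(x)\,(\exp(x')-1)\,(\exp(y')-1)\ .\]
To reach a contradiction, it remains to see that $\sigma_5\neq0$ in $P$. We define a linear form $\lambda$ on $e_1\Lambda\oplus e_2\Lambda$ by
\[\lambda\big(e_1\,x^ix'\,y^{n-i}y'\big)=2^i\ ,\qquad\lambda\big(e_2\,x^ix'\,y^{n-i}y'\big)=1\qquad\text{for }0\leqslant i\leqslant n\ ,\]
and by zero on all the other monomials. It vanishes on the right multiples of the first two relations of (\ref{linear}). For the third relation, the only multiple to check is $(e_1-e_2)x'y^ny'$, on which $\lambda$ takes the value $1-1=0$. For the fourth one, it is $(e_1+e_2)x^nx'y'$, on which $\lambda$ takes the value $2^n+1=0$. So $\lambda$ is defined on $P$, and $\lambda(\sigma_5)=2^n/n!\neq0$. This contradicts (\ref{dimension}). Since $r-2=(p+1)/2$, the proof is complete.
\end{proof}

\begin{thebibliography}{DGMS75}

\bibitem[AS16]{AS16} M.~Abouzaid and I.~Smith. The symplectic arc algebra is formal. \emph{Duke Math. J.}, 165:985--1060, 2016.

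\bibitem[Ani85]{Ani85} D.~Anick. Diophantine equations, Hilbert series, and undecidable spaces. \emph{Ann. of Math.}, 122:87--112, 1985.

\bibitem[Ber97]{Ber97} P.~Berthelot. Alt\'erations de vari\'et\'es alg\'ebriques (d'apr\`es A.~J.~de Jong). S\'eminaire Bourbaki, expos\'e 815. \emph{Ast\'erisque}, 241:273--311, 1997.

\bibitem[Bog80]{Bog80} F.~Bogomolov. Sur l'alg\'ebricit\'e des repr\'esentations $\ell$-adiques. \emph{C. R. Acad. Sci. Paris}, 290:701--703, 1980.

\bibitem[Car08]{Car08} X.~Caruso. Conjecture de l'inertie mod\'er\'ee de Serre. \emph{Invent. Math.}, 171:629--699, 2008.

\bibitem[CH22]{CH22} J.~Cirici and G.~Horel. \'Etale cohomology, purity and formality with torsion coefficients. \emph{J. Topol.}, 15:2270--2297, 2022.

\bibitem[Del80]{Del80} P.~Deligne. La conjecture de Weil, II. \emph{Publ. Math. IH\'ES}, 52:137--252, 1980.

\bibitem[DGMS75]{DGMS75} P.~Deligne, P.~Griffiths, J.~Morgan and D.~Sullivan. Real homotopy theory of K\"ahler manifolds. \emph{Invent. Math.}, 29:245--274, 1975.

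\bibitem[DCH21]{DCH21} G.~Drummond-Cole and G.~Horel. Homotopy transfer and formality. \emph{Ann. Inst. Fourier}, 71:2079--2116, 2021.

\bibitem[Eke86]{Eke86} T.~Ekedahl. Two examples of smooth projective varieties with nonzero Massey products. In \emph{Algebra, algebraic topology and their interactions}, Lecture Notes in Math. 1183, pages 128--132. Springer, 1986.

\bibitem[Emp24]{Emp24} C.~Emprin. Kaledin classes and formality criteria. arXiv preprint, April 2024.

\bibitem[Emp26]{Emp26} C.~Emprin. Formality transmission. arXiv:2610.39767, 2026.

\bibitem[Fal83]{Fal83} G.~Faltings. Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern. \emph{Invent. Math.}, 73:349--366, 1983.

\bibitem[FL82]{FL82} J.-M.~Fontaine and G.~Laffaille. Construction de repr\'esentations $p$-adiques. \emph{Ann. Sci. \'Ecole Norm. Sup.}, 15:547--608, 1982.

\bibitem[FM87]{FM87} J.-M.~Fontaine and W.~Messing. $p$-adic periods and $p$-adic \'etale cohomology. \emph{Contemp. Math.}, 67:179--207, 1987.

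\bibitem[Hui15]{Hui15} C.~Y.~Hui. $\ell$-independence for compatible systems of (mod $\ell$) representations. \emph{Compos. Math.}, 151:1215--1241, 2015.

\bibitem[Kad80]{Kad80} T.~Kadeishvili. On the homology theory of fibre spaces. \emph{Russian Math. Surveys}, 35(3):231--238, 1980.

\bibitem[Kal07]{Kal07} D.~Kaledin. Some remarks on formality in families. \emph{Mosc. Math. J.}, 7:643--652, 2007.

\bibitem[LP11]{LP11} M.~Larsen and R.~Pink. Finite subgroups of algebraic groups. \emph{J. Amer. Math. Soc.}, 24:1105--1158, 2011.

\bibitem[Lit18]{Lit18} D.~Litt. Arithmetic representations of fundamental groups I. \emph{Invent. Math.}, 214:605--639, 2018.

\bibitem[PQ26]{PQ26} A.~P\'al and G.~Quick. On the completed group algebra and formality for pro-$p$ groups. arXiv:2612.15091, 2026.

\bibitem[PS10]{PS10} S.~Papadima and A.~Suciu. The spectral sequence of an equivariant chain complex and homology with local coefficients. \emph{Trans. Amer. Math. Soc.}, 362:2685--2721, 2010.

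\bibitem[Sen73]{Sen73} S.~Sen. Lie algebras of Galois groups arising from Hodge--Tate modules. \emph{Ann. of Math.}, 97:160--170, 1973.

\bibitem[Ser72]{Ser72} J.-P.~Serre. Propri\'et\'es galoisiennes des points d'ordre fini des courbes elliptiques. \emph{Invent. Math.}, 15:259--331, 1972.

\bibitem[Ser94]{Ser94} J.-P.~Serre. Sur la semi-simplicit\'e des produits tensoriels de repr\'esentations de groupes. \emph{Invent. Math.}, 116:513--530, 1994.

\bibitem[Sta75]{Sta75} J.~Stallings. Quotients of the powers of the augmentation ideal in a group ring. In \emph{Knots, groups, and 3-manifolds}, Ann. of Math. Studies 84, pages 101--118. Princeton University Press, 1975.

\bibitem[Sul77]{Sul77} D.~Sullivan. Infinitesimal computations in topology. \emph{Publ. Math. IH\'ES}, 47:269--331, 1977.

\bibitem[Win02]{Win02} J.-P.~Wintenberger. D\'emonstration d'une conjecture de Lang dans des cas particuliers. \emph{J. Reine Angew. Math.}, 553:1--16, 2002.

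\end{thebibliography}

\end{document}
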